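\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\GL}{GL}

\title[Additivity of Waring rank]{Additivity of Waring rank: a wider catalecticant
criterion and the exact one-sided criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Teitler proved that Waring rank is additive on forms in independent variables, and that
minimal decompositions split, when every summand attains the catalecticant bound.
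In degree $d\ge3$ we show that the ranks may exceed that bound by a total of $4d-8$ for
additivity, and of $3d-7$ for splitting. We then compute, for every form $G$, the minimum
over all $F$ of $\rk(F\oplus G)-\rk F$, and we classify the forms whose rank is additive
with every partner. It follows that the symmetric Strassen conjecture fails in every
degree $d\ge3$, even when one summand is a binary form.
\end{abstract}
\maketitle

\section{Introduction}

We work over $\C$. Throughout, $d\ge3$ and $e=d-1$. The \emph{Waring rank} $\rk F$ of
$F\in S^dV$ is the least $r$ such that $F=\ell_1^d+\dots+\ell_r^d$ with $\ell_i\in V$.
An expression with $r=\rk F$ is a \emph{Waring decomposition}. The \emph{essential space}
of $F$ is the smallest $U\subseteq V$ with $F\in S^dU$, and $F$ is \emph{concise} if
$U=V$. Let $h_s(F)$ be the dimension of the space of partial derivatives of $F$ of order
$s$. Then $h_s(F)=h_{d-s}(F)\le\rk F$. This is the catalecticant bound.

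We write $F_1\oplus\dots\oplus F_k$ for a sum of forms in independent variables. For
$1\le s\le d-1$, the function $h_s$ is additive on such sums. The two questions of
\cite{T} are whether $\rk$ is additive too, and whether every Waring decomposition of the
sum \emph{splits} into Waring decompositions of the $F_i$.

\subsection*{Known results}
Fix $s$ with $1\le s\le d-1$, and define the \emph{total excess}
\[
\delta=\sum_{i=1}^k\bigl(\rk F_i-h_s(F_i)\bigr).
\]
Teitler's main theorem \cite[Theorem 1.9]{T} gives additivity and splitting when
$\delta=0$. Macias Marques and Postinghel extended additivity to $\delta=1$
\cite[\S1.2]{T}. For two cubics, Li \cite{Li1} recently proved additivity when the two
excesses are at most $4$ and $5$. Additivity is also known for monomials \cite{CCG}, for
two binary forms \cite{CCC}, and for the families in \cite{CCCGW}. Splitting is
conjectured in general, and proved for several families, in \cite{CCO}.

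Less is known when only one summand is restricted. Carlini, Catalisano and Chiantini
\cite{CCC} proved that $y_1^d+\dots+y_q^d$ is additive with every partner. For a concise
cubic $G$ in $m$ variables, Li \cite{Li1} proved $\rk(F\oplus G)\ge\rk F+2m-\rk G$.
Li \cite{Li2} also proved that Hankel tensors, which include binary forms, are additive
with every partner whose tensor rank equals its Waring rank.

In the negative direction, Shitov disproved additivity of tensor rank \cite{S1}. His
preprint \cite{S2} reports counterexamples for Waring rank as well. (I rely on the account
of \cite{S2} in \cite{Li1}, which concerns cubics.)

\subsection*{New results}
The first result strengthens Teitler's theorem directly.

\begin{mainthm}\label{A}
Let $F_1,\dots,F_k$ be forms of degree $d\ge3$ with total excess $\delta$.
\begin{enumerate}
\item[(a)] If $\delta<3(d-2)$, every Waring decomposition of
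$F_1\oplus\dots\oplus F_k$ splits.
\item[(b)] If $\delta\le4(d-2)$, then $\rk(F_1\oplus\dots\oplus F_k)=\sum\rk F_i$.
\end{enumerate}
\end{mainthm}

To my knowledge, (a) is new for all $d\ge3$ and (b) is new for all $d\ge4$. For $d=3$,
part (b) follows from \cite{Li1}. I do not claim that these thresholds are optimal. As an
example, a general sextic in four variables has rank $21$ and $h_3=20$, so the
catalecticant criterion does not apply to it, as noted in \cite{CMM}. Theorem~\ref{A}
gives additivity for up to sixteen such summands.

The main result settles the one-sided problem. For $G\in S^dW$, put
\[
\mu_W(G)=\max_\varphi\bigl(2\dim\varphi(W)-\rk\varphi(G)\bigr).
\]
Here $\varphi$ runs over all linear maps defined on $W$, acting on forms by substitution.

\begin{mainthm}\label{B}
Let $d\ge3$ and let $0\ne G\in S^dW$ be concise. Then
\[
\min_F\bigl(\rk(F\oplus G)-\rk F\bigr)=\mu_W(G),
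\]
where $F$ runs over all forms of degree $d$ in any number of variables. The minimum is
attained by an $F$ such that, in some Waring decomposition of $F\oplus G$, every term
involves both sets of variables.
\end{mainthm}

\begin{mainthm}\label{C}
A form $G$ of degree $d\ge3$ satisfies $\rk(F\oplus G)=\rk F+\rk G$ for every $F$ if and
only if, after a linear change of variables,
\begin{equation}\label{normal}
G=\sum_{i=1}^p\bigl((x_i+u_i)^d-x_i^d\bigr)+\sum_{j=1}^qy_j^d .
\end{equation}
Here $p,q\ge0$, the $x_i$ and $y_j$ are distinct variables, and the $u_i$ are nonzero,
possibly dependent, linear forms in further variables.
\end{mainthm}

For example, the cubics $xyz$ and $u(x_1^2+\dots+x_p^2)$ with $p\ge2$ are additive with
every partner, while $x^2y$ is not.

\begin{maincor}\label{D}
The following hold in every degree $d\ge3$.
\begin{enumerate}
\item[(a)] For every binary form $G$ of rank at least $3$, there is an $F$ with
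$\rk(F\oplus G)=\rk F+2$. This includes $G=x^{d-1}y$, which has rank $d$.
\item[(b)] There is an $F$ such that some Waring decomposition of $F\oplus y^d$ does not
split.
\item[(c)] The difference between the Waring rank and the tensor rank of a complex
symmetric tensor of order $d$ can be arbitrarily large.
\end{enumerate}
\end{maincor}

So both questions of \cite{T} have negative answers in every degree $d\ge3$. A general
binary form of degree $d\ge4$ has rank $h_{\lfloor d/2\rfloor}\ge3$. By (a), it is
therefore not enough to impose Teitler's hypothesis on one of two summands. Part (c)
concerns Comon's conjecture. Complex counterexamples to it are given in \cite{S3,Lo}, and
differences $2$ and $3$ in order three are obtained in \cite{Li3}.

The partner $F$ in Theorem~\ref{B} is not explicit and has many variables. We take a
general solution $(a_i)$ of the equations saying that $\sum_{i=1}^R(a_i+b_i)^d$ has no
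mixed terms, where $\sum b_i^d=G$, and we put $F=\sum a_i^d$. We show that every Waring
decomposition of $F$ agrees, up to boundedly many terms, with
$\sum(a_i+\varphi(b_i))^d$ for a single linear map $\varphi$. This determines $\rk F$.
The use of general points to disprove additivity goes back to \cite{S1}.

Section~\ref{s:elem} proves the lower bound in Theorem~\ref{B} and deduces
Theorem~\ref{C} from Theorem~\ref{B}. Section~\ref{s:A} proves Theorem~\ref{A}.
Sections~\ref{s:def}--\ref{s:con} construct $F$ and do not use Section~\ref{s:A}.

\section{Two elementary lemmas}\label{s:elem}

The first lemma is a symmetric version of the substitution method.

\begin{lemma}\label{extra}
Let $U\subseteq V$ and $H\in S^dU$. Suppose that $H=\sum_{i=1}^N\ell_i^d$ and that the
images of the $\ell_i$ in $V/U$ span a space of dimension $k$. Then $N\ge\rk H+2k$.
\end{lemma}

\begin{proof}
We may assume $V=U\oplus U'$ with $\dim U'=k$. Write $\ell_i=a_i+b_i$ accordingly, with
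$b_1,\dots,b_k$ a basis of $U'$. The form $\sum_{i>k}b_i^d=-\sum_{i\le k}b_i^d$ is
concise in $U'$, so $N\ge2k$.

The determinant of the $k$ vectors $b_i-\zeta_ib_{k+i}$ has degree at most one in each
$\zeta_i$, and is nonzero at $\zeta=0$. Hence it is nonzero for some choice with all
$\zeta_i^d=-1$. Let $\pi\colon V\to U$ be the projection whose kernel is spanned by the
$\ell_i-\zeta_i\ell_{k+i}$. Then $H=\sum\pi(\ell_i)^d$, and the first $2k$ terms cancel
in pairs.
\end{proof}

\begin{proposition}\label{lower}
If $G\in S^dW$ is concise, then $\rk(F\oplus G)\ge\rk F+\mu_W(G)$ for every $F\in S^dV$.
\end{proposition}

\begin{proof}
Let $F\oplus G=\sum_{i=1}^R(a_i+b_i)^d$ with $a_i\in V$ and $b_i\in W$. Since
$G=\sum b_i^d$ is concise, the $b_i$ span $W$. For a surjection $\varphi\colon W\to W'$
we have $F=\sum(a_i+\varphi(b_i))^d-\varphi(G)$ in $S^d(V\oplus W')$. Lemma~\ref{extra}
gives $R+\rk\varphi(G)\ge\rk F+2\dim W'$.
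\end{proof}

In particular $\rk(F\oplus y^d)=\rk F+1$, as in \cite{CCC}. The next lemma can also be
deduced from the splitting theorem of Lovitz and Petrov \cite{LP}. We give a direct proof.

\begin{lemma}\label{cubes}
Let $\lambda_1,\dots,\lambda_N$ be vectors with $\sum w_i\lambda_i^3=0$, where $w_i\ne0$
whenever $\lambda_i\ne0$. Group the nonzero $\lambda_i$ into proportionality classes, and
call a class \emph{balanced} if its terms sum to zero. If there are $p$ balanced classes
and $q$ others, then $2p+q\le N$ and
\[
\dim\Span(\lambda_1,\dots,\lambda_N)\le p+\frac{2q}5\le\frac N2-\frac q{10}.
\]
\end{lemma}

\begin{proof}
A balanced class has at least two members, so $2p+q\le N$. Combining the terms in each
unbalanced class gives pairwise nonproportional nonzero vectors $v_1,\dots,v_q$ with
$\sum v_i^3=0$. Let $E$ be their span and $s=\dim E$. It suffices to prove $q\ge5s/2$.

Choose a basis $f_1,\dots,f_s$ among the $v_i$. Since $\sum f_i^3$ is concise, the
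remaining $v_i$ contain another basis $g_1,\dots,g_s$. Put
$D=\Span(f_i^2)\cap\Span(g_j^2)$. Differentiating $\sum v_i^3=0$ gives $s$ independent
linear relations among the $v_i^2$. Hence $q-s\ge2s-\dim D$, and it remains to show
$\dim D\le s/2$.

View quadrics as maps $E^*\to E$, and let $E_0$ be the image of a general $Q_0\in D$. The
$f_i$ occurring in $Q_0$ form a basis of $E_0$, and so do the $g_j$ occurring in $Q_0$.
The map $Q\mapsto QQ_0^{-1}$ embeds $D\subseteq S^2E_0$ in the algebra of endomorphisms
of $E_0$ that are diagonal in both bases. This algebra has a basis of orthogonal
idempotents. None has rank one, because no $f_i$ is proportional to a $g_j$. So its
dimension is at most $s/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}, assuming Theorem~\ref{B}]
The case $G=0$ is trivial. Let $G$ be as in \eqref{normal}, and let $W$ be the span of
its $2p+q$ linear forms. Their $e$th powers are linearly independent, as the terms
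$x_i^{e-1}u_i$ show. So a first-order derivative that kills $G$ kills all these linear
forms, and $G$ is concise in $W$. Setting all $u_i$ to zero gives
$\mu_W(G)\ge2(p+q)-q\ge\rk G$. Proposition~\ref{lower} now gives additivity.

Conversely, let $G\in S^dW$ be concise and additive with every $F$. Take a Waring
decomposition $G=\sum_{i=1}^r\ell_i^d$. By Theorem~\ref{B}, there is a map $\varphi$ of
some rank $k$ with $r+\rk\varphi(G)=2k$. Take the $\varphi(\ell_i)$ together with the
linear forms of a Waring decomposition of $-\varphi(G)$. These $2k$ vectors span a
$k$-dimensional space, and their $d$th powers sum to zero. Differentiate $d-3$ times in a
general direction and apply Lemma~\ref{cubes}. It shows that the vectors form $k$
proportional pairs lying on independent lines. Hence the $d$th powers cancel within each
pair.

The $\varphi(\ell_i)$ span $\varphi(W)$, so each pair contains at least one of them. If a
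pair contains just one, say $\varphi(\ell)$, put $y=\ell$. If it consists of
$\varphi(\ell)$ and $\varphi(\ell')$, choose $x=\zeta\ell$ with $\zeta^d=-1$ and
$\varphi(x)=\varphi(\ell')$. Then $u=\ell'-x$ lies in $\ker\varphi$, and
$\ell^d+\ell'^d=(x+u)^d-x^d$. By minimality $u\ne0$. The resulting $x$'s and $y$'s are
independent modulo $\ker\varphi$, which gives \eqref{normal}.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{s:A}

We use two classical facts. A binary form of degree $d$ has rank at most $d$
\cite[\S1.3]{IK}. By Macaulay's bound \cite[Theorem 4.2.10]{BH}, applied to the apolar
algebra, $h_j\le j$ implies $h_{j+1}\le h_j$. If $G$ has $\beta$ essential variables,
then $h_1(G)=h_{d-1}(G)=\beta$, so the second fact gives
\begin{equation}\label{mac}
h_j(G)\ge\min(\beta,3)\qquad(1\le j\le d-1).
\end{equation}

Fix a Waring decomposition $F\oplus G=\sum_{i\in Z}\ell_i^d$, where
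$\ell_i=a_i+b_i\in V\oplus W$. Call $i$ \emph{mixed} if $a_i\ne0$ and $b_i\ne0$.
A \emph{block} is a nonempty set $Y$ of mixed indices such that
\[
\sum_{i\in Y}\ell_i^d=F_Y\oplus G_Y,\qquad\text{where}\quad
F_Y=\sum_{i\in Y}a_i^d,\quad G_Y=\sum_{i\in Y}b_i^d .
\]
The set of all mixed indices is a block or is empty. The same holds for the difference of
two nested blocks. So the mixed indices are a disjoint union of minimal blocks.

\begin{lemma}\label{block}
Let $Y$ be a minimal block, and let $F_Y$ and $G_Y$ have $\alpha$ and $\beta$ essential
variables. For $1\le s\le d-1$ we have $|Z|-h_s(F\oplus G)\ge3(d-2)$. If
$\alpha,\beta\ge2$, then $|Z|-h_s(F\oplus G)\ge4(d-2)$.
\end{lemma}

\begin{proof}
The terms indexed by $Y$ form a Waring decomposition of $F_Y\oplus G_Y$. By
Lemma~\ref{extra}, their linear forms lie in its essential space. So the $a_i$ and the
$b_i$ with $i\in Y$ span spaces of dimensions $\alpha$ and $\beta$. We may assume
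$1\le\alpha\le\beta$. Put $\epsilon=0$ if $\alpha=1$, and $\epsilon=1$ otherwise.

For $X\subseteq Z$, evaluation at the $\ell_i$ maps polynomial functions on $V\oplus W$
to the algebra $\C^X$. Let $N_j(X)$ be the image of the degree $j$ part of the ideal
generated by the products $xy$ with $x\in V^*$, $y\in W^*$. The form
$\sum_{i\in X}\ell_i^d$ has no mixed monomials exactly when every vector of $N_d(X)$ has
coordinate sum zero. Put $n_j=\dim N_j(Y)$. Then $n_1=0$ and $n_d\le|Y|-1$. We claim that
\begin{equation}\label{growth}
n_{j+1}\ge n_j+h_j(G_Y)+\epsilon\qquad(1\le j\le d-1).
\end{equation}

Let $B_j\subseteq\C^Y$ be the image of the degree $j$ part of the ideal generated by
$W^*$. The map $v\mapsto\sum_{i\in Y}v_i\ell_i^{d-j}$ kills $N_j(Y)\subseteq B_j$, and it
sends $B_j$ onto the space of order $j$ derivatives of $G_Y$. Hence
$\dim B_j\ge n_j+h_j(G_Y)$. Choose $x\in V^*$ that is nonzero on every $a_i$ with
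$i\in Y$. The inclusion $xB_j\subseteq N_{j+1}(Y)$ proves \eqref{growth} if $\alpha=1$.

For $\alpha\ge2$ we show that this inclusion is strict. We use a stabilizer argument, as
in Kneser's theorem for products of codes \cite{MZ} (see also \cite{Li2}). Suppose that
$xB_j=N_{j+1}(Y)$. For any $x'\in V^*$ we have $x'B_j\subseteq N_{j+1}(Y)$. So
multiplication by $x'/x$ preserves $N_{j+1}(Y)$, and therefore preserves $N_d(Y)$. Choose
$x'$ with $x'/x$ nonconstant on $Y$. The indicator function of a level set
$Y'\subsetneq Y$ is a polynomial in $x'/x$, so it also preserves $N_d(Y)$. Then $Y'$ is a
block, contrary to minimality. This proves \eqref{growth}.

Put $g=\min(\beta,3)+\epsilon$. By \eqref{mac} and \eqref{growth}, $n_j\ge(j-1)g$ for
$1\le j\le d$. Thus
\[
1+(d-1)g\le|Y|\le\rk F_Y+\rk G_Y .
\]
For $(\alpha,\beta)=(1,1),(1,2),(2,2)$ this gives, respectively, $d\le2$, $2d-1\le d+1$
and $3d-2\le2d$. All three are false. So $\beta\ge3$ and $g=3+\epsilon$.

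Finally, let $C_j\subseteq\C^Z$ be the image of all forms of degree $j$. Then
$h_s(F\oplus G)$ is the rank of the standard bilinear pairing on $C_s\times C_{d-s}$. The
subspace $N_s(Z)\subseteq C_s$ is orthogonal to $C_{d-s}$, and $C_s$ is orthogonal to
$N_{d-s}(Z)$. Also $N_j(Z)$ surjects onto $N_j(Y)$. Therefore
\[
h_s(F\oplus G)\le\dim C_s-n_s\le|Z|-n_{d-s}-n_s\le|Z|-(d-2)g.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
(a) Suppose a Waring decomposition of $H=F_1\oplus\dots\oplus F_k$ does not split. Then
it has a mixed index with respect to some $F_i$ and the sum of the other summands.
Lemma~\ref{block} gives $3(d-2)\le\rk H-h_s(H)\le\delta$.

(b) Suppose additivity fails, and take the least $j$ for which it fails for
$F_1,\dots,F_j$. Put $F=F_1\oplus\dots\oplus F_{j-1}$ and $G=F_j$, so that
$\rk(F\oplus G)<\rk F+\rk G$. Partition the mixed indices of a Waring decomposition of
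$F\oplus G$ into minimal blocks. Some block satisfies $|Y|<\rk F_Y+\rk G_Y$. Otherwise,
replacing each block by Waring decompositions of $F_Y$ and $G_Y$ would give a split
decomposition that is no longer. A $d$th power is additive with every partner, so this
block has $\alpha,\beta\ge2$. Hence $4(d-2)\le\rk(F\oplus G)-h_s(F\oplus G)<\delta$.
\end{proof}

\section{A dimension estimate}\label{s:def}

From now on, all fields $K$ are countable subfields of $\C$. The \emph{deficiency} of
$z\in\C^N$ over $K$ is
\[
\df(z/K)=N-\trdeg_KK(z).
\]
It is the codimension of the smallest algebraic set defined over $K$ that contains $z$.
If $K$ is algebraically closed, every irreducible variety $X$ defined over $K$ has a
\emph{generic point}, that is, a complex point with $\df(z/K)=\codim X$. We use the
following standard rules, often without comment.
\begin{enumerate}
\item[(D1)] $\df(z,z'/K)=\df(z/K)+\df(z'/K(z))\ge\df(z/K)+\df(z'/K)$.
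\item[(D2)] If $K\subseteq K'$, then $\df(z/K)\le\df(z/K')\le\df(z/K)+\trdeg_KK'$.
\item[(D3)] A surjective linear map defined over $K$ does not increase deficiency.
\item[(D4)] If $z$ satisfies polynomial equations over $K$ of degree at most $f$, where
$f\ge1$, then $\df(z/K)$ is at least the codimension of the common zero set of their
degree $f$ parts.
\end{enumerate}
Rule (D4) holds because a nonempty affine variety has the same dimension as its cone at
infinity.

The \emph{singular locus} of a form $Q$ on a vector space is the set where $dQ=0$. We
write $Q(\cdot,\dots,\cdot)$ for the polarization of $Q$. The next lemma is in the spirit
of Birch's use of singular loci \cite{Bi}.

\begin{lemma}\label{fano}
Let $2\le f\le d$, $n\ge2$ and $\kappa\ge1$. Let $\mathcal Q$ be a $\kappa$-dimensional
space of forms of degree $f$ on a vector space $\Lambda$. Suppose that the singular locus
of every nonzero member has codimension at least $w$. Let $X\subseteq\Lambda^n$ be the
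set of $n$-tuples on whose span all of $\mathcal Q$ vanishes. Then
\begin{equation}\label{bound}
\codim X\ \ge\ \sum_{q=1}^{n-1}\min\Bigl\{\kappa\binom{q+f-2}{f-1},\frac w2\Bigr\}
\ \ge\ \gamma n\min\{\kappa n^{f-1},w\},
\end{equation}
where $\gamma>0$ depends only on $d$.
\end{lemma}

\begin{proof}
The second inequality follows by keeping the terms with $q\ge n/2$.

For the first, choose coordinates on $\Lambda$ and an algebraically closed field $K$ over
which $\mathcal Q$ is defined. Let $u=(u_1,\dots,u_n)$ be a generic point of a component
of $X$ of maximal dimension. Put $t_q=\df(u_q/K(u_1,\dots,u_{q-1}))$, so that
$\sum t_q=\codim X$. The connected group $\GL_n$ preserves each component of $X$. So for
$g\in\GL_n(\Q)$, the point $ug$ is a generic point of the same component, and it gives
the same numbers $t_q$. Exchanging $u_q$ and $u_{q+1}$ shows that $t_q\le t_{q+1}$.

Fix $q<n$, and let $\xi_1,\dots,\xi_q$ be the standard basis of $\C^q$. Consider
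\[
\Psi\colon\mathcal Q\otimes S^{f-1}\C^q\to\Lambda^*,\qquad
Q\otimes\xi_{i_1}\cdots\xi_{i_{f-1}}\mapsto Q(u_{i_1},\dots,u_{i_{f-1}},\cdot),
\]
and let $\rho$ be its rank. The image of $\Psi$ is defined over $K(u_1,\dots,u_q)$ and
annihilates $u_{q+1}$. Hence $\rho\le t_{q+1}$. If $\Psi$ is injective, this gives
$t_{q+1}\ge\kappa\binom{q+f-2}{f-1}$.

Otherwise $\ker\Psi$ contains an element $P$ with at most $\rho+1$ nonzero coordinates in
a $K$-basis, one of them equal to $1$. Thus $\trdeg_KK(P)\le\rho$. After a change of
basis in $\GL_q(\Q)$, applied also to $u_1,\dots,u_q$, we may assume that the coefficient
$Q_0\in\mathcal Q$ of $\xi_q^{f-1}$ in $P$ is nonzero. Now $\Psi(P)=0$ is a system of
equations for $u_q$ over $K(u_1,\dots,u_{q-1},P)$. Its part of degree $f-1$ is
$Q_0(u_q,\dots,u_q,\cdot)$. By (D4) and (D2),
\[
w\le\df(u_q/K(u_1,\dots,u_{q-1},P))\le t_q+\rho\le2t_{q+1}.
\]
In both cases $t_{q+1}$ is at least the $q$th term of the sum in \eqref{bound}.
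\end{proof}

The \emph{weight} of a vector is its number of nonzero entries. The \emph{minimum weight}
of a subspace is the least weight of its nonzero vectors.

\begin{corollary}\label{diag}
Let $f,n,\kappa$ be as above. Let $B\subseteq\C^I$ be a $\kappa$-dimensional subspace
defined over $K$, of minimum weight at least $w$. Let $a=(a_i)_{i\in I}$ with
$a_i\in\C^n$. Suppose that, for each $\beta$ in a $K$-basis of $B$,
\[
\sum_{i\in I}\beta_ia_i^f+(\text{terms of degree $<f$ in $a$, with coefficients in $K$})=0 .
\]
Then both lower bounds in \eqref{bound} hold for $\df(a/K)$.
\end{corollary}

\begin{proof}
Regard $a$ as a matrix with rows $a_i$. The equation $\sum\beta_ia_i^f=0$ says that the
form $\sum\beta_iX_i^f$ on $\C^I$ vanishes on the span of the $n$ columns. The singular
locus of this form has codimension equal to the weight of $\beta$. Apply (D4) and
Lemma~\ref{fano}.
\end{proof}

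\section{Rigidity of nearly generic power sums}\label{s:rig}

Put $\eta=1/(2d)$. Given vectors $a_i,c_j\in\C^n$ and a subspace $L$, a \emph{matching
modulo $L$} is a set of pairs $(i,j)$, using each $i$ and each $j$ at most once, such
that $a_i^d$ and $c_j^d$ have the same image in $S^d(\C^n/L)$.

\begin{proposition}\label{rigid}
For every $C$ there is a $C'$ such that the following holds for all sufficiently large
$n$. Suppose that
\begin{equation}\label{two}
\sum_{i=1}^Ra_i^d=\sum_{j=1}^rc_j^d,\qquad a_i,c_j\in\C^n,\quad r\le R .
\end{equation}
Suppose that $\df(a/K)\le nt$, where $\max\{1,Rn^{-\eta}\}\le t\le Cn^{e-1}$. Then there
are a subspace $L$ with $\dim L\le C'$ and a matching modulo $L$ that misses at most
$C't$ of the indices $i$.
\end{proposition}

\begin{proof}
Implied constants, and the meaning of ``large $n$'', depend only on $C$ and $d$. Form the
$(R+r)\times n$ matrix with rows $a_i$ and $c_j$, and let $u_1,\dots,u_n\in\C^{R+r}$ be
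its columns. By \eqref{two}, the form
\[
\Phi=X_1^d+\dots+X_R^d-Y_1^d-\dots-Y_r^d
\]
vanishes on their span.

\smallskip
\emph{Step 1: the columns lie in a space $\Lambda$ on which $\Phi$ is very singular.}
Put $k=\lceil n^{1-\eta}\rceil$. Then $R\le Cn^{e-1+\eta}=o(k^e)$. There are at least
$n/(2k)$ disjoint groups of $k$ coordinates of $\C^n$. By (D1), for one of these groups
the projections $z_i\in\C^k$ of the $a_i$ satisfy $\df(z/K)\le2kt$. We may assume that it
consists of the first $k$ coordinates.

Let $U=\Span(z_1^e,\dots,z_R^e)$ have dimension $R-\sigma$, and choose a basis of $U$
among the $z_i^e$. The other $\sigma$ points lie in the cone $\{v\in\C^k:v^e\in U\}$,
which is defined over the field generated by the chosen points. If this cone has
dimension $\nu$, then $\nu$ of the coordinates are algebraically independent on one of
its components. Their monomials of degree $e$ are linearly independent there, so
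$\nu^e/e!\le\dim U\le R$. Thus $\nu\le k/2$ for large $n$. It follows that
$\sigma k/2\le\df(z/K)$, so $\sigma\le4t$.

Define
\[
\Lambda=\{v\in\C^{R+r}:\Phi(u_{i_1},\dots,u_{i_e},v)=0
\text{ for all }i_1,\dots,i_e\le k\}.
\]
It contains all $n$ columns. The coefficients of $X_1,\dots,X_R$ in its defining equations
form a matrix of rank $R-\sigma$. Hence $\dim\Lambda\le r+\sigma\le R+4t$.

Let $K_1$ be the algebraic closure of $K(u_1,\dots,u_k)$. Then $\Lambda$ is defined over
$K_1$, and $\trdeg_KK_1\le2Rk\le4nt$. So $\df(a/K_1)\le5nt$. This has two consequences.
First, the projection of $\Lambda$ to $\C^R$ has dimension at least $R-5t$. Second, the
set of $n$-tuples in $\Lambda^n$ on whose span $\Phi$ vanishes has dimension at least
$n(R-5t)$, so its codimension is at most $9nt$.

Let $w$ be the codimension in $\Lambda$ of the singular locus of $\Phi|_\Lambda$. If
$\Phi|_\Lambda=0$, then $w=0$. Otherwise Lemma~\ref{fano} gives
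$\gamma\min\{n^e,w\}\le9t$. Since $t=o(n^e)$, we have $w=O(t)$ in both cases.

\smallskip
\emph{Step 2: pairing the indices.}
We pass to a tangent space of the singular locus, an idea used by Cohen and Moshkovitz
\cite{CM}. Let $\Gamma$ be a component of the singular locus of codimension $w$. Choose a
smooth point $s\in\Gamma(K_1)$ at which every coordinate that is not identically zero on
$\Gamma$ is nonzero. The tangent space $T=T_s\Gamma$ is defined over $K_1$ and has
codimension $w$ in $\Lambda$.

For $\tau\in T$, take a holomorphic arc $\psi(x)=s+x\tau+x^2\tau'+\cdots$ in $\Gamma$.
Then $\Phi(\psi(x),\dots,\psi(x),v)=0$ for all $v\in\Lambda$. The coefficients of $x$ and
$x^2$ give
\[
\Phi(s^{e-1},\tau,v)=0,\qquad
\binom e2\Phi(s^{e-2},\tau,\tau,v)+e\,\Phi(s^{e-1},\tau',v)=0,
\]
where exponents denote repeated arguments. Put $v=\tau'$ in the first equation and
$v=\tau$ in the second. We obtain $\Phi(s^{d-3},\tau,\tau,\tau)=0$ for all $\tau\in T$.

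This is a relation among the cubes of the $R+r$ coordinate functions on $T$. By the choice
of $s$, each nonzero coordinate function has a nonzero coefficient in it. Put $t_1=5t+w$.
The functions $X_i|_T$ span a space of dimension at least $R-t_1$. By Lemma~\ref{cubes}
and $r\le R$, there are at most $10t_1$ unbalanced classes. The $R$ functions $X_i|_T$
meet at least $R-t_1$ classes, so at least $R-2t_1$ classes contain exactly one of them.
At least $R-12t_1$ of these classes are balanced, and each of those contains some
$Y_j|_T$.

After renumbering, we therefore have a set $I$ with $|I|\ge R-12t_1$ and nonzero
$\lambda_i\in K_1$ such that $Y_i=\lambda_iX_i$ on $T$ for $i\in I$. Let $K_2$ be obtained
from $K_1$ by adjoining the coordinates of all unpaired $a_i$ and $c_j$, and the $nw$
coordinates of the images of $u_1,\dots,u_n$ in $\Lambda/T$. Each function
$Y_i-\lambda_iX_i$ on $\Lambda$ factors through $\Lambda/T$. So, for a constant $C_1$,
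\begin{equation}\label{affine}
c_i=\lambda_ia_i+\delta_i\ \text{ with }\delta_i\in K_2^n\quad(i\in I),\qquad
\df\bigl((a_i)_{i\in I}/K_2\bigr)\le C_1nt .
\end{equation}

\smallskip
\emph{Step 3: the subspace $L$.}
Fix an integer $\kappa>2^e(C_1+1)C/\gamma$. Put $\varepsilon_i=\lambda_i^ec_i-a_i$ for
$i\in I$. Take a maximal family of disjoint $\kappa$-element subsets of $I$ on each of
which the $\varepsilon_i$ are linearly independent. Let $\omega$ be the number of these
subsets. We claim that $\omega=O(t)$, and we may assume $\omega\ge1$.

Write vectors as $v=(v'',v')\in\C^\kappa\oplus\C^{n-\kappa}$. After a rational change of
coordinates, the $\varepsilon_i''$ from each of the $\omega$ subsets form a basis of
$\C^\kappa$. Let $K_3=K_2(a_i'':i\in I)$. For large $n$, this adjoins at most
$\kappa R\le nt$ numbers. The vectors $c_i''$ and $\varepsilon_i''$ are defined over
$K_3$. The component of \eqref{two} in $\C^\kappa\otimes S^e\C^{n-\kappa}$ says that
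\[
\sum_{i\in I}\bigl(c_i''\otimes(\lambda_ia_i'+\delta_i')^e-a_i''\otimes(a_i')^e\bigr)
\]
equals a tensor defined over $K_3$. This is a system of equations in the $a_i'$ whose
part of degree $e$ is $\sum\varepsilon_i''\otimes(a_i')^e$. The $\kappa$ coordinates of
$(\varepsilon_i'')_{i\in I}$ span a $\kappa$-dimensional subspace of $\C^I$ of minimum
weight at least $\omega$. For $n\ge2\kappa$, Corollary~\ref{diag} and \eqref{affine} give
\[
\gamma\,\frac n2\,\min\bigl\{\kappa(n/2)^{e-1},\omega\bigr\}\le(C_1+1)nt .
\]
By the choice of $\kappa$ and the bound $t\le Cn^{e-1}$, the minimum is not its first
entry. So $\omega=O(t)$.

Remove the $\omega$ subsets from $I$, leaving $I'$, and put
$L=\Span(\varepsilon_i:i\in I')$. By maximality, $\dim L<\kappa$.

\smallskip
\emph{Step 4: the scalars.}
Let a bar denote reduction modulo $L$. For $i\in I'$ we have
$\bar c_i^{\,d}=\theta_i\bar a_i^{\,d}$, where $\theta_i=\lambda_i^{-ed}$. Let $K_4$ be
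obtained from $K_2$ by adjoining a basis of $L$ and the $a_i$ with $i\in I\setminus I'$.
Identify $\C^n/L$ with $\C^{n'}$ over $K_4$. Then $(\bar a_i)_{i\in I'}$ has deficiency
$O(nt)$ over $K_4$. By \eqref{two}, the form $\sum_{i\in I'}(1-\theta_i)\bar a_i^{\,d}$
is defined over $K_4$. Suppose that $\omega'>0$ of the $\theta_i$ differ from $1$.
Corollary~\ref{diag} gives $\gamma n'\min\{(n')^e,\omega'\}=O(nt)$, so $\omega'=O(t)$.
The pairs $(i,i)$ with $i\in I'$ and $\theta_i=1$ form the required matching.
\end{proof}

\section{Construction of the partner}\label{s:con}

Fix $G\in S^dW$ with $m=\dim W\ge1$. In this construction $G$ need not be concise, and it
may be zero. Choose nonzero $p_1,\dots,p_h\in W$ with $\sum p_j^d=G$, such that no nonzero
homogeneous polynomial of degree at most $e$ on $W$ vanishes at all of them. This is
possible because we may append cancelling pairs $p,\zeta p$ with $\zeta^d=-1$ to any
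decomposition.

Let $n$ be large. Implied constants below are independent of $n$. Put
\[
V=\C^n,\qquad M=\lceil n^{e-1+\eta}\rceil,\qquad R=hM .
\]
Thus $n^{e-1}=o(M)$ and $R=o(n^e)$. Let $b_1,\dots,b_R$ list each vector $M^{-1/d}p_j$
exactly $M$ times, so that $\sum b_i^d=G$. The space
\[
B=\{(y(b_1),\dots,y(b_R)):y\in W^*\}\subseteq\C^R
\]
has dimension $m$ and minimum weight at least $M$. Let $K$ be an algebraically closed
field containing the coordinates of the $b_i$.

Consider the following equations for $a=(a_1,\dots,a_R)\in V^R$:
\begin{equation}\label{mixed}
\sum_{i=1}^Ra_i^j\otimes b_i^{d-j}=0\qquad(1\le j\le e).
\end{equation}
The number of scalar equations is
\[
E=\sum_{j=1}^e\dim S^jV\cdot\dim S^{d-j}W=\frac{mn^e}{e!}+O(n^{e-1}).
\]
Since $a=0$ is a solution, there is a solution $a$ with $\df(a/K)\le E$. Fix one, and put
$F=\sum a_i^d$. Then
\begin{equation}\label{sum}
F\oplus G=\sum_{i=1}^R(a_i+b_i)^d,\qquad
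\sum_{i=1}^R\beta_ia_i^e=0\quad(\beta\in B).
\end{equation}
We write $a_I=(a_i)_{i\in I}$.

\begin{lemma}\label{generic}
For large $n$, every $I$ with $|I|\le M/2$ satisfies $\df(a_I/K)=0$.
\end{lemma}

\begin{proof}
Let $J$ be the complement of $I$. For $\beta$ in a $K$-basis of $B$, the form
$\sum_{i\in J}\beta_ia_i^e$ is defined over $K(a_I)$. The restriction of $B$ to $J$ has
dimension $m$ and minimum weight at least $M/2\ge2m\binom{n+e-2}{e-1}$.
Corollary~\ref{diag} gives
\[
\df(a_J/K(a_I))\ge m\sum_{q=1}^{n-1}\binom{q+e-2}{e-1}
=m\binom{n+e-2}{e}=E-O(n^{e-1}).
\]
By (D1), it follows that
\begin{equation}\label{almost}
\df(a_I/K)=O(n^{e-1})\quad\text{uniformly for all $I$ with $|I|\le M/2$.}
\end{equation}

We claim that the Jacobian of \eqref{mixed} with respect to $a_J$ has rank $E$ at $a$.
A nontrivial linear combination of the equations has the form $\sum_iP(a_i,b_i)$. Here
$P\ne0$ is a polynomial on $V\oplus W$ whose terms have bidegrees $(j,d-j)$ with
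$1\le j\le e$. If the claim fails, then for some such $P$ all first partial derivatives
along $V$ vanish at $(a_i,b_i)$ for every $i\in J$.

Choose a nonzero partial derivative $P'$ among these. It has degree at most $e-1$ on $V$,
so it has $O(n^{e-1})$ coefficients. As a polynomial on $V$, its coefficients are
homogeneous polynomials on $W$ of degree at most $e$. So $P'(\cdot,b_i)\ne0$ for at least
$M$ indices $i$. Choose a set $I'\subseteq J$ of $\lfloor M/2\rfloor$ such indices. Each
$a_i$ with $i\in I'$ satisfies a nontrivial equation over $K(P')$. Hence
$\df(a_{I'}/K)\ge\lfloor M/2\rfloor-O(n^{e-1})$. This contradicts \eqref{almost} and
proves the claim.

So the solution set of \eqref{mixed} with $a_I$ held fixed has codimension $E$ near the
point $a_J$. Therefore $\df(a_J/K(a_I))\ge E$, and (D1) gives $\df(a_I/K)=0$.
\end{proof}

\begin{lemma}\label{relations}
For every $C$ there is a $C'$ such that the following holds for large $n$. Let
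$L\subseteq V$ with $\dim L\le C$, and let $\beta\in\C^R$ satisfy
$\sum\beta_i\bar a_i^{\,e}=0$ in $S^e(V/L)$. Then $\beta$ differs from an element of $B$
in at most $C'$ entries.
\end{lemma}

\begin{proof}
By \eqref{sum}, we may replace $\beta$ by an element of least weight $w$ in $\beta+B$.
Assume $w>0$. Let $K'$ be obtained from $K$ by adjoining the entries of $\beta$ and a
basis of $L$. Then $\trdeg_KK'\le w+Cn$. Put $n'=n-\dim L$ and
$w_1=2(m+1)\binom{n+e-2}{e-1}$. For large $n$ we have $w_1\le M/2$.

Suppose $w\ge w_1$. Then $B+\C\beta$ has dimension $m+1$ and minimum weight at least
$w_1$. Corollary~\ref{diag} gives
\[
(m+1)\binom{n'+e-2}{e}\le\df(\bar a/K')\le E+R+Cn .
\]
The left side is asymptotic to $(m+1)n^e/e!$ and the right side to $mn^e/e!$. This is
impossible for large $n$.

So $w<w_1=O(n^{e-1})$, and Lemma~\ref{generic} applies to the support $I$ of $\beta$. Now
Corollary~\ref{diag} gives
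\[
\gamma n'\min\{(n')^{e-1},w\}\le\df(\bar a_I/K')\le w+Cn .
\]
The left side is at least a positive constant times $nw$. Hence $w=O(1)$.
\end{proof}

\begin{proposition}\label{rankF}
For large $n$, we have $\rk F\ge R-\mu_W(G)$.
\end{proposition}

\begin{proof}
Let $F=\sum_{j=1}^rc_j^d$ be a Waring decomposition. Then $r\le R$.

\smallskip
\emph{Matching all but boundedly many terms.}
Apply Proposition~\ref{rigid} with $t$ a large constant multiple of $n^{e-1}$. We get a
subspace $L$ of dimension $O(1)$ and a matching modulo $L$. Let $I_0$ and $J_0$ be the
sets of unmatched indices $i$ and $j$. Then $|J_0|\le|I_0|=O(n^{e-1})$, and
\[
\sum_{i\in I_0}\bar a_i^{\,d}=\sum_{j\in J_0}\bar c_j^{\,d}\quad\text{in }S^d(V/L).
\]
Adjoin a basis of $L$ to $K$. By Lemma~\ref{generic}, $\bar a_{I_0}$ has deficiency at
most $n\dim L$ over the resulting field. So Proposition~\ref{rigid} applies in $V/L$ with
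$t=O(1+|I_0|n^{-\eta})$. It enlarges $L$ by $O(1)$ dimensions and extends the matching,
leaving $O(1+|I_0|n^{-\eta})$ indices unmatched. Perform this step $(e-1)/\eta$ times,
a number independent of $n$. Afterwards both $\dim L$ and $|I_0|$ are $O(1)$.

Enlarge $L$ to contain all unmatched $a_i$ and $c_j$. Its dimension is still $O(1)$.
Relabel the matched $c_j$ and multiply them by $d$th roots of unity, so that
$c_i-a_i\in L$ for every $i$ in the set $I$ of matched indices.

\smallskip
\emph{The differences come from one linear map.}
Write $V=L\oplus V'$ and identify $V'$ with $V/L$. The component of
$\sum c_j^d=\sum a_i^d$ in $L\otimes S^eV'$ is
\[
\sum_{i\in I}(c_i-a_i)\otimes\bar a_i^{\,e}=0 .
\]
Apply Lemma~\ref{relations} to each of the $\dim L$ coordinates of $(c_i-a_i)_{i\in I}$,
extended by zero outside $I$. We obtain a linear map $\varphi\colon W\to L$ such that
$c_i=a_i+\varphi(b_i)$ for all but $O(1)$ indices $i\in I$. Move the exceptional pairs
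into $I_0$ and $J_0$. We still have $|I_0|=O(1)$ and $R-r=|I_0|-|J_0|$.

\smallskip
\emph{Counting the remaining terms.}
Applying $v+b\mapsto v+\varphi(b)$ to \eqref{sum} gives
$F+\varphi(G)=\sum_{i=1}^R(a_i+\varphi(b_i))^d$. Subtracting $F=\sum c_j^d$, we get
\[
\varphi(G)=\sum_{i\in I_0}(a_i+\varphi(b_i))^d-\sum_{j\in J_0}c_j^d .
\]
By Lemma~\ref{generic}, the $a_i$ with $i\in I_0$ are linearly independent for large $n$.
So modulo $\varphi(W)$, the linear forms on the right span a space of dimension at least
$|I_0|-\dim\varphi(W)$. Lemma~\ref{extra}, with $U=\varphi(W)$, gives
\[
|I_0|+|J_0|\ge\rk\varphi(G)+2\bigl(|I_0|-\dim\varphi(W)\bigr).
\]
Hence $R-r=|I_0|-|J_0|\le2\dim\varphi(W)-\rk\varphi(G)\le\mu_W(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Proposition~\ref{lower} gives the lower bound for every $F$. For the $F$ constructed
above, \eqref{sum} and Propositions~\ref{lower} and~\ref{rankF} give
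\[
R\ge\rk(F\oplus G)\ge\rk F+\mu_W(G)\ge R .
\]
So equality holds throughout, and \eqref{sum} is a Waring decomposition. Every $b_i$ is
nonzero by construction, and every $a_i$ is nonzero by Lemma~\ref{generic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
(a) A map $\varphi$ of rank $2$ contributes $4-\rk G\le1$ to the maximum defining
$\mu_W(G)$. A map of rank $1$ contributes at most $2$, with equality when its kernel is
spanned by a linear factor of $G$. So $\mu_W(G)=2$, and Theorem~\ref{B} applies.

(b) Apply the last statement of Theorem~\ref{B} to $G=y^d$.

(c) Carry out the construction with $G=0$ and $\dim W=m$. Then $\mu_W(0)=2m$, so
$\rk F\ge R-2m$ by Proposition~\ref{rankF}. As a tensor,
$F=\sum(a_i+b_i)^{\otimes d}$. For large $n$ we have $M\ge d$. So there are disjoint index
sets $I_1,\dots,I_d$ on each of which the $b_i$ form a basis of $W$. Let
$\pi_j\colon V\oplus W\to V$ be the projection whose kernel is spanned by the $a_i+b_i$
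with $i\in I_j$. The map $\pi_1\otimes\dots\otimes\pi_d$ fixes $F$ and kills $dm$ of the
terms. So $F$ has tensor rank at most $R-dm$. The difference of the two ranks is at least
$(d-2)m$, and $m$ is arbitrary.
\end{proof}

\end{document}
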